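\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}
\newcommand{\g}{\mathfrak g}\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}\newcommand{\fs}{\mathfrak s}
\newcommand{\uu}{\mathfrak u}\newcommand{\bp}{\mathbf p}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\St}{St}\DeclareMathOperator{\irr}{irr}

\title{Spectral equivalence of general linear groups over local fields, for all primes}
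\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Let $F,F'$ be non-archimedean local fields with isomorphic residue fields. We show that the Hecke algebras of $\GL_n(F)$ and $\GL_n(F')$ relative to the $m$-th principal congruence subgroups are isomorphic for all $n,m\ge1$. The isomorphism preserves the Plancherel measure and extends to the full Hecke algebras. There is no assumption on the residue characteristic or on the ramification. Thus, for $\GL_n$, the algebras in Kazhdan's theorem on close local fields are isomorphic even when the fields are not close.
\end{abstract}

\section{Introduction}
\subsection{Motivation and main results}

Let $F$ be a non-archimedean local field with ring of integers $\cO$, maximal ideal $\fp$ and residue field $\F_q$ of characteristic $p$. We ask how much of $F$ can be recovered from the complex representations of $\GL_n(F)$ and of its compact subgroups.

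Onn \cite{Onn} conjectured that the group algebra of $\GL_n(\cO/\fp^m)$ depends only on $n,m,q$. Singla \cite{Singla} proved the case $m=2$, and Onn, Prasad and Singla \cite{OPS} treated groups of type $A_2$ away from small primes. Hadas \cite{Hadas} compared $\F_q[t]/(t^m)$ with the Witt vectors of length $m$ for any smooth linear group scheme, when $p$ is large in terms of the group and of $m$. For $\SL_2$ and $p=2$ the analogous statement fails \cite{HS}.

The group algebra of $\GL_n(\cO/\fp^m)$ has a counterpart for $G=\GL_n(F)$. Put $K_0=\GL_n(\cO)$ and $K_m=1+M_n(\fp^m)$. Let $\cH(G)=C_c^\infty(G)$ be the convolution algebra, with $\vol K_0=1$, and let $e_m$ be the idempotent of $K_m$. The counterpart is $\cH(G,K_m)=e_m\cH(G)e_m$. Its simple modules are the non-zero spaces $\pi^{K_m}$, for $\pi\in\irr(G)$.

Kazhdan \cite{Kaz} proved that $\cH(G,K_m)$ is unchanged when $F$ is replaced by a close field, that is, one with the same ring $\cO/\fp^l$ for a large enough $l$ (see also \cite{Lem,Gan}). This does not compare $\Q_p$ with $\F_p((t))$ beyond level one. Karemaker \cite{Kar} showed, in characteristic zero, that the Morita class of $\cH(\GL_2(F))$ is independent of $F$, while $\cH(G)$ with its $L^1$-norm determines $F$. She asked whether Morita equivalence can be replaced by isomorphism, and which invariants of $F$ the algebra $\cH(G)$ determines. The module categories for $n>2$ are discussed in \cite{Rep}.

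Our main result shows that no invariant beyond $q$ can be recovered, even together with a level and the Plancherel measure. A prime marks the objects attached to a second field $F'$.

\begin{thm}\label{main}
Let $F,F'$ be non-archimedean local fields whose residue fields have the same cardinality, and let $n\ge1$. There is a bijection $\pi\mapsto\pi'$ from $\irr(\GL_n(F))$ to $\irr(\GL_n(F'))$ such that:
\begin{enumerate}
\item $\dim\pi^{K_m}=\dim(\pi')^{K'_m}$ for all $\pi$ and all $m\ge1$.
\item It carries the Plancherel measure to the Plancherel measure.
\item For every $m\ge1$, it is induced by an algebra isomorphism $\Phi:\cH(G)\to\cH(G')$ with $\Phi(e_m)=e_m'$ and $\Phi(f)(1)=f(1)$ for all $f$.
\end{enumerate}
In particular,
\[\cH(\GL_n(F),K_m)\cong\cH(\GL_n(F'),K'_m)\qquad\text{for all }n,m\ge 1.\]
\end{thm}

The theorem applies, for example, to $\Q_2$ and $\F_2((t))$, in every rank and at every level. The main difficulty is the range $p\le n$. There the cuspidal representations do not all come from characters of tamely ramified extensions, and the wild extensions of the two fields are very different.

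We deduce Theorem \ref{main} from the following result. For a cuspidal representation $\pi_0$ of $\GL_n(F)$, let $\St_r(\pi_0)$ be the generalized Steinberg representation of $\GL_{nr}(F)$.

\begin{thm}\label{second}
The cuspidal representations of the groups $\GL_n(F)$, up to unramified twist, are parametrized by a set that depends only on $q$, in such a way that $\dim\St_r(\pi_0)^{K_m}$ depends only on $q,r,m$ and the parameter of $\pi_0$.
\end{thm}

\begin{remark}
The hypothesis on the residue fields is necessary in (3), since $e_1(1)=|\GL_n(\F_q)|$. The map $\Phi$ is not canonical. We do not claim that it respects the involutions or the subalgebras $\C[K_0/K_m]$. In particular, we do not settle Onn's conjecture; what we prove is its analogue for $\GL_n(F)$.
\end{remark}

Our main tool is the theory of simple characters of Bushnell and Kutzko \cite{BK}. Moving through the building and passing between levels by means of nilpotent orbits is an idea from the work of Howe and Moy \cite{HM} and from the homogeneity theorems of Waldspurger and DeBacker \cite{DeB}. Our induction is parallel to the recursion for Shalika germs of tamely ramified elements \cite{Wal,KT}. Lemma \ref{local} is what lets us carry it out in the wild case.

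\subsection{Preliminaries, notations, and terminology}
\begin{itemize}
\item Representations are smooth and complex, and cuspidal ones are irreducible. If $\theta$ is a character of a compact open subgroup, $\pi^\theta$ is the $\theta$-isotypic subspace of $\pi$.
\item Two characters of compact open subgroups \emph{intertwine} if one agrees with a conjugate of the other on the intersection of their domains. Any two that occur in the same irreducible representation intertwine.
\item Valuations on extensions of $F$ are normalized by $\mathrm{val}(F^\times)=\Z$.
\item For each $f$ we fix a field $\F_{q^f}$ and a non-trivial additive character $\bar\psi$ of it. A finite extension $E/F$ with residue degree $f$ always comes with three choices: an identification of its residue field with $\F_{q^f}$, a uniformizer $\varpi$, and an additive character $\psi_E$ whose restriction to $\cO_E$ is inflated from $\bar\psi$.
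\end{itemize}

\subsection{Structure of the paper}
Section \ref{sec:ring} shows how to recognize a projective module over an affine Hecke algebra from dimensions. Sections \ref{sec:lin} and \ref{sec:simple} contain the linear algebra and the facts on simple characters that we need. Theorem \ref{second} is proved in Section \ref{sec:fixed}, which opens with a sketch. Theorem \ref{main} is proved in Section \ref{sec:main}.

\section{Ring theory}\label{sec:ring}

Let $R=\bigotimes_a\cH(r_a,q_a)$ be a finite tensor product of affine Hecke algebras of type $\GL_{r_a}$ with parameters $q_a>1$, and put $r=\sum r_a$. As a vector space, $R=R_0\otimes\C[X_1^{\pm1},\dots,X_r^{\pm1}]$, where the finite Hecke algebra $R_0$ is semisimple. The algebra $R$ is a finite module over its center $Z$, which is an affine algebra of dimension $r$.

A \emph{test family} is a family of $R$-modules $M_\nu$, indexed by the tuples $\nu$ of partitions of the $r_a$, such that $M_\nu|_{R_0}$ is induced from the sign character of the Young subalgebra of type $\nu$. In this section $P,P'$ are finitely generated projective left $R$-modules.

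\begin{lemma}\label{stable}
Let $(M_\nu),(M'_\nu)$ be test families. If $\dim\Hom(P,M_\nu)=\dim\Hom(P',M'_\nu)$ for all $\nu$, then $P\oplus R^j\cong P'\oplus R^j$ for some $j$.
\end{lemma}
\begin{proof}
The subalgebra $R^+=R_0\otimes\C[X_1,\dots,X_r]$ is noetherian and graded, with degree zero part $R_0$. The Koszul complex gives a finite free resolution of $R^+/R^+_{>0}$, so $R^+$ has finite global dimension. By Grothendieck's theorem on regular graded rings \cite[XII, \S3]{Bass}, the Grothendieck groups of projective modules over $R_0$ and $R^+$ coincide.

Since $R$ is a central localization of the regular ring $R^+$, its Grothendieck group is generated by the modules $R\otimes_{R_0}S$ with $S$ simple. We have $\Hom_R(R\otimes_{R_0} S,M_\nu)=\Hom_{R_0}(S,M_\nu)$. The dimensions of these spaces form an invertible matrix, a tensor product of Kostka matrices, which is the same for both families. So $P$ and $P'$ have the same class.
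\end{proof}

The next lemma is a variant of the cancellation theorem of Bass \cite[IV, \S3]{Bass}. The ideal $I$ will account for the one-dimensional representations of $G$.

\begin{lemma}\label{cancel}
Let $I$ be a two-sided ideal of $R$. Assume that either $I=R$, or $R/I\cong\C[z^{\pm1}]$ and $IP\ne P$. Assume also that
\[\dim\Hom(P,M)\ge\dim M+r\]
for every simple module $M$ with $IM\neq0$. If $P\oplus R^j\cong P'\oplus R^j$, then $P\cong P'$.
\end{lemma}
\begin{proof}
The hypotheses pass from $P$ to $P\oplus R$, so we may take $j=1$. Call an element $v$ of a finitely generated projective module $Q$ unimodular if some map $Q\to R$ sends it to $1$. Equivalently, evaluation at $v$ maps $\Hom(Q,M)$ onto $M$ for every simple $M$. It is enough to move any unimodular $(v,a)\in P\oplus R$ to $(0,1)$ using the automorphisms
\[(v,a)\mapsto(v+au,a),\qquad (v,a)\mapsto(v,a+\phi(v)),\]
where $u\in P$ and $\phi\in\Hom(P,R)$. If $v$ is unimodular, this takes two steps. So we only need to make $v$ unimodular.

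If $I\ne R$, then $P/IP$ is a non-zero free module over a Euclidean ring, and the Euclidean algorithm lets us assume that $a\in I$. Then $v+au$ satisfies the surjectivity condition at all simple modules killed by $I$, for every $u$.

Choose a finite-dimensional subspace $U\subseteq P$ with $ZU=P$. Let $M$ be simple of dimension $d$ with $IM\ne0$. The condition fails for $v+au$ at $M$ exactly when there is a non-zero $\xi\in M^*$ with
\[\xi(\phi(v))+\xi(a\phi(u))=0\qquad\text{for all }\phi\in\Hom(P,M).\]
In that case $\xi\circ a\neq0$, because $(v,a)$ is unimodular. Also $\phi(U)=M$ for $\phi\ne0$. So for fixed $(M,\xi)$ these equations define an affine subspace of $U$ of codimension $\dim\Hom(P,M)\ge d+r$.

There are finitely many possible $d$. The simple modules of dimension $d$ form a variety of dimension at most $r$, since each central character is shared by finitely many of them. The line $\C\xi$ adds $d-1$ parameters. Hence a generic $u\in U$ makes $v+au$ unimodular.
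\end{proof}

\section{Graded linear algebra}\label{sec:lin}

Let $E/F$ have ramification index $e$ and residue degree $f$. Put $V=E^k$ and $B=\End_EV$. A point $x\in\Q^k$ defines the lattice function
\[s\longmapsto\{v\in E^k:\mathrm{val}(v_a)+x_a\ge s\text{ for all }a\}.\]
Let $\fa_{x,s}$, respectively $\fa_{x,s+}$, consist of the elements of $\End_FV$ that raise this filtration by at least $s$, respectively by more than $s$. Put $U_x^0=\fa_{x,0}^\times$, $U_x^s=1+\fa_{x,s}$ for $s>0$, and $U_x^{s+}=1+\fa_{x,s+}$ for $s\geq0$. Monomial matrices whose non-zero entries are powers of $\varpi$ act on the points $x$, by permutations and by translations in $\frac1e\Z^k$. All points and levels below are rational.

The space
\[\g_{x,s}=(\fa_{x,s}\cap B)/(\fa_{x,s+}\cap B)\]
has an $\F_{q^f}$-basis formed by the matrices $\varpi^jE_{ab}$ with $j/e+x_a-x_b=s$. So these spaces, their products, and the group $L_x=\g_{x,0}^\times$ depend only on $q,e,f,x,s$, and not on $F$ or $E$. We identify $\g_{x,-\rho}$ with the character group of $\g_{x,\rho}$ by $\langle X,Y\rangle=\bar\psi(\tr XY)$.

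Fix $\rho>0$ and write $e\rho=u/v$ in lowest terms. Let $\varphi\in\F_{q^f}[T]$ be monic and irreducible.

\begin{defn}
An element $X\in\g_{x,-\rho}$ has \emph{type} $\varphi$ if $\varphi(\varpi^uX^v)$ is nilpotent. Thus $X$ has type $T$ exactly when it is nilpotent.
\end{defn}

For $\varphi\ne T$, consider the graded ring
\[D=\F_{q^f}[\varpi^{\pm1},C]/(\varphi(\varpi^uC^v)),\qquad\deg\varpi=1/e,\quad\deg C=-\rho.\]
Its non-zero homogeneous elements are invertible. It has the basis $1,C,\dots,C^{l-1}$ over $\F_{q^f}[\varpi^{\pm1}]$, where $l=v\deg\varphi$. Put $w=(0,-\rho,\dots,-(l-1)\rho)$. Multiplication by $C$ is an element of $\g_{w,-\rho}$ of type $\varphi$, which we also call $C$. For $\varphi=T$ we put $D=\F_{q^f}[\varpi^{\pm1}]$, $l=1$, $w=0$ and $C=0$.

For $y\in\Q^h$, let $y*w=(y_a+w_j)_{a,j}\in\Q^{hl}$. We write elements of $\g_{y*w,s}$ as $h\times h$ block matrices, and embed $C$ block-diagonally. For $\lambda\in\Z^h$, define
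\[S_\lambda=C+\{X\in\g_{y*w,-\rho}: \text{the block }X_{ab}\text{ vanishes unless }\lambda_a>\lambda_b\}.\]

\begin{lemma}\label{linear}
Suppose that $\g_{x,-\rho}$ contains an element of type $\varphi$. Then a monomial matrix moves $x$ to a point $y*w$. For $x=y*w$:
\begin{enumerate}
\item Every element of type $\varphi$ is $L_x$-conjugate to an element of some $S_\lambda$.
\item An $L_x$-invariant function supported on the elements of type $\varphi$ is determined by its sums over the sets $S_\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X$ have type $\varphi$. It acts on the graded space $\mathrm{gr}_xV$. Put $N_X=X$ if $\varphi=T$, and $N_X=\varphi(\varpi^uX^v)$ otherwise. The quotients $\ker N_X^{j}/\ker N_X^{j-1}$ are graded $D$-modules with $C$ acting as $X$. So they are sums of shifts of $D$. This gives the form of $x$. The multiset of all these shifts, up to isomorphism, is determined by the graded dimension of $\mathrm{gr}_xV$. Lifting homogeneous bases of the quotients, we conjugate $X$ into a set $S_\lambda$ whose block flag is $(\ker N_X^j)_j$. This proves (1).

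The orbit of $X$ is determined by the graded dimensions of the $\ker N_X^j$. For $\varphi=T$ this is the Jordan form of a homogeneous nilpotent operator. For $\varphi\ne T$ the operator $X$ is invertible, and the assertion is the rational canonical form of $\varpi^uX^v$, applied in one degree from each class modulo $\frac1e\Z+\rho\Z$.

Now take a non-zero invariant function as in (2). Choose $X$ in its support with $\sum_{j\le k}\mathrm{rank}(\ker N_X^j)$ maximal, and put it in $S_\lambda$ as above. Every $X_1\in S_\lambda$ has $\ker N_{X_1}^j\supseteq\ker N_X^j$ for all $j$. So $S_\lambda$ meets the support only in the orbit of $X$, and the sum over $S_\lambda$ is not zero.
\end{proof}

\section{Simple characters}\label{sec:simple}

The results quoted in this section hold for every $F$. They are proved for lattice chains in \cite{BK}, and extended to lattice sequences in \cite{BK2} and \cite[\S2]{SS}. Our lattice functions are lattice sequences with a rescaled index.

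\subsection{Paths}

\begin{defn}
A \emph{path} is a finite, possibly empty, sequence $\bp=((\rho_1,\varphi_1),\dots,(\rho_i,\varphi_i))$. Here $\rho_1>\dots>\rho_i>0$ are rational, and $\varphi_j\ne T$ is a monic irreducible polynomial over $\F_{q^{f_{j-1}}}$, where
\[e_0=f_0=1,\qquad e_j=\mathrm{lcm}(e_{j-1},\text{denominator of }\rho_j),\qquad f_j=f_{j-1}\deg\varphi_j.\]
We put $\rho_0=\infty$.
\end{defn}

The set of paths depends only on $q$. To each path we attach, once and for all, an element $\beta$ such that $E=F[\beta]$ has invariants $e_i,f_i$. We also attach, for all $k$ and all $x\in\Q^k$, compact open subgroups $H_x\subseteq J_x$ of $\GL_F(E^k)$ and a simple character $\theta_x$ of $H_x$. The groups are $H^1(\beta)$ and $J(\beta)$ of \cite{BK}, and the $\theta_x$ are transfers of one another. A superscript $s$ or $s+$ means intersection with $U_x^s$ or $U_x^{s+}$.

For the empty path, $\beta=0$, $H_x=U_x^{0+}$, $J_x=U_x^0$ and $\theta_x=1$.

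Suppose that the data for $\bp$ are chosen, and let $\bp^*$ be obtained by appending $(\rho,\varphi)$. Take $l,w,C$ from Section \ref{sec:lin}. Choose $c\in\fa_{w,-\rho}\subseteq\End_F(E^l)$ such that the character $\psi_c(1+Y)=\psi_F(\tr cY)$ induces $\langle C,\cdot\rangle$ on $\g_{w,\rho}$, and put $\beta^*=\beta+c$. By \cite[2.2.3]{BK}, $\beta^*$ defines a simple stratum at every level below $\rho$, and $E^*=F[\beta^*]$ is a field with invariants $e_{i+1},f_{i+1}$. We identify $E^l$ with $E^*$ so that $w$ becomes the point $0$. Then the point $y$ for $E^*$ is the point $x=y*w$ for $E$. By \cite[\S3.1]{BK},
\begin{equation}\label{groups}
\begin{aligned}
H_y^{*,s+}&=H_x^{s+},& J_y^{*,s}&=J_x^s &&(s\ge\rho/2),\\
H_y^{*,s+}&=(U_y^{s+}\cap B^*)H_x^{\rho/2+},& J_y^{*,s}&=(U_y^s\cap B^*)J_x^{\rho/2}&&(0\le s\le\rho/2).
\end{aligned}
\end{equation}
The character $\theta_w\psi_c$ of $H_w^{\rho/2+}$ is simple for $\beta^*$, and extends to a simple character of $H^*_0$ \cite[3.3.18--3.3.21]{BK}. We choose such an extension, and let the $\theta_y^*$ be its transfers. With $c$ embedded block-diagonally, Theorem \ref{facts}(1) gives
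\begin{equation}\label{chars}
\theta_y^*=\theta_x\psi_c\quad\text{on }H_x^{\rho/2+}.
\end{equation}

\subsection{Known properties}

Fix a path of length $i$. For $0\le\rho<\rho_i$, let $\theta_{x,\rho}$ be the restriction of $\theta_x$ to $H_x^{\rho+}$. If $\rho>0$, an \emph{extension} of $\theta_{x,\rho}$ means a character $\chi$ of $H_x^\rho$ that extends it. Its \emph{derivative} is the element of $\g_{x,-\rho}$ given by the restriction of $\chi\theta_x^{-1}$ to $U_x^\rho\cap B$.

\begin{thm}\label{facts}
Let $0<\rho<\rho_i$.
\begin{enumerate}
\item Any two characters $\theta_x,\theta_y$ agree on $H_x\cap H_y$. Monomial matrices permute them, and $J_x$ normalizes $\theta_x$. For any partition of the coordinates into blocks, $H_x$ and its filtration subgroups have Iwahori decompositions. The character $\theta_x$ is trivial on the unipotent factors, and is the product of the characters of the blocks on the Levi factor.
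\item The pairing $\theta_x([g,h])$ on $J_x^\rho/H_x^\rho$ is non-degenerate.
\item The intertwining set of $\theta_x$ is $J_x^{0+}B^\times J_x^{0+}$. That of $\theta_{x,\rho}$ is $\Gamma B^\times\Gamma$, for a group $\Gamma\subseteq U_x^{0+}$ that normalizes $H_x^\rho$ and $\theta_{x,\rho}$. Two extensions of $\theta_{x,\rho}$ are $\Gamma$-conjugate if and only if they have the same derivative.
\item If an extension of $\theta_{x,\rho}$ occurs in a cuspidal representation, then its derivative has type $\varphi$ for some $\varphi$.
\end{enumerate}
\end{thm}

For (1) see \cite[\S\S3.3, 3.6, 7.1]{BK}, for (2) see \cite[3.4.1]{BK}, and for (3) see \cite[3.3.2, 3.3.9, 1.4.10]{BK}; in each case see \cite[\S2]{SS} for lattice sequences. Part (4) says that a cuspidal representation contains no split stratum and no split character; see \cite[\S\S8.2--8.3]{BK}, \cite[\S\S3, 6]{BK2} and \cite[\S4]{SS}.

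Let $\eta_x$ be the unique irreducible representation of $J_x^{0+}$ containing $\theta_x$. It has dimension $[J_x^{0+}:H_x]^{1/2}$, and its character vanishes outside $H_x$. At the point $0\in\Q^k$ we have $J_0/J_0^{0+}=\GL_k(\F_{q^{f_i}})$. Fix a $\beta$-extension $\kappa$ of $\eta_0$ to $J_0$ \cite[\S5.2]{BK}.

\begin{thm}\label{types}
\begin{enumerate}
\item Suppose that $z$ defines a lattice chain and $\fa_{z,0}\subseteq\fa_{0,0}$. Then $\eta_z$ and the restriction of $\kappa$ to $(U_z^{0+}\cap B)J_0^{0+}$ induce the same irreducible representation of $U_z^{0+}$ \cite[5.1.15, 5.2.5]{BK}.
\item Consider the cuspidal representations of $\GL_F(E^k)$ that contain $\theta_z$ for some lattice chain $z$. Up to unramified twist, they correspond bijectively to the cuspidal representations $\sigma$ of $\GL_k(\F_{q^{f_i}})$, through the types $\kappa\otimes\sigma$ \cite[\S\S6.2, 8.3--8.4]{BK}.
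\item If $\pi_0$ is such a representation, then $\St_r(\pi_0)^{\theta_0}\cong\kappa\otimes\tau$, now on $E^{kr}$. Here $\tau$ is the generic constituent of the parabolic induction of $r$ copies of a cuspidal representation of $\GL_k(\F_{q^{f_i}})$ \cite[\S\S5--6]{SZ}.
\end{enumerate}
\end{thm}

By Green's character formula \cite{Green}, the values of $\tr\tau$ on unipotent elements depend only on $q^{f_i},k,r$.

\subsection{Some lemmas}

\begin{lemma}\label{cells}
\begin{enumerate}
\item The volumes of $H_x$ and $J_x^{0+}$ depend only on $q,\bp,x$.
\item The pair $(H_x^{\rho+},\theta_{x,\rho})$ is constant on the cells of a locally finite arrangement of rational hyperplanes in the variables $(x,\rho)$. The arrangement is periodic under $\frac1e\Z^k$ and does not depend on $F$.
\item If $(x_1,s)$ is close enough to $(x,\rho)$, then $H_x^{\rho+}\subseteq H_{x_1}^{s+}\subseteq J_x^\rho$.
\end{enumerate}
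\end{lemma}
\begin{proof}
By \eqref{groups}, for $s\le\rho/2$ the index of $H_x^{\rho/2+}$ in $H_y^{*,s+}$ is the index of $U_y^{\rho/2+}\cap B^*$ in $U_y^{s+}\cap B^*$, and similarly for $J$. This gives (1) by induction.

Let $B_j$ be the centralizer of the field attached to the first $j$ terms of $\bp$, and put $\rho_{i+1}=0$. By \eqref{groups}, $H_x^{\rho+}$ is the product of the groups $U_x^{s_j+}\cap B_j$, where $s_j=\max(\rho,\rho_{j+1}/2)$. Likewise $J_x^\rho$ is the product of the groups $U_x^{s_j}\cap B_j$. This gives (3). It also gives (2), with the hyperplanes on which $x_a-x_b$ is congruent to $\rho$ or to some $\rho_j/2$ modulo $\frac1e\Z$, the case $a=b$ included.
\end{proof}

\begin{lemma}\label{sametype}
Let $\chi,\chi_1$ be extensions of $\theta_{x,\rho},\theta_{y,\rho}$ that intertwine. If the derivative of $\chi$ has type $\varphi$, then so does that of $\chi_1$.
\end{lemma}
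\begin{proof}
Let $N$ be a common multiple of $e$ and of the denominators of $x,y,\rho$. Write $\chi=\theta_x\psi_c$ with $c\in\fa_{x,-\rho}$. Replace $V$ by $V^N$, $x$ by $(x_a+j/N)_{a,\,0\le j<N}$, and $c$ by $c\oplus\dots\oplus c$. Do the same for $\chi_1$. By the Iwahori decomposition, the new characters still intertwine. The two new points differ by a monomial matrix. So we may assume $x=y$.

By Theorem \ref{facts}(3), after conjugating $\chi$ and $\chi_1$ by elements of $\Gamma$, they are intertwined by some $b\in B^\times$. This does not change the derivatives $X,X_1$. Since $b$ intertwines $\theta_x$, it intertwines the characters of $U_x^\rho\cap B$ given by $X$ and $X_1$. By duality, some lifts of $X$ and $X_1$ to $B$ are conjugate under $b$. Hence $\varpi^uX^v$ and $\varpi^uX_1^v$ have the same characteristic polynomial.
\end{proof}

\section{Fixed vectors}\label{sec:fixed}

For a path $\bp$ of length $i$ and an admissible representation $\pi$ of $\GL_F(E^k)$, define
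\[d_\bp(x,\rho)=\vol(H_x^{\rho+})\cdot\dim\pi^{\theta_{x,\rho}}\qquad(x\in\Q^k,\ 0\le\rho<\rho_i).\]
For the empty path, $d_\emptyset(0,m-1)=\vol(K_m)\dim\pi^{K_m}$.

\medskip\noindent\emph{Sketch of the proof of Theorem \ref{second}.} Near a point $(x,\rho)$, all values of $d_\bp$ are sums of a single function on the finite space $\g_{x,-\rho}$. For $\pi=\St_r(\pi_0)$ this function is supported on the elements of one type. By Lemma \ref{linear}, it can then be recovered from values at slightly lower levels, taken either for $\bp$ or for the next longer path. So we can start at level zero, where the values come from a finite general linear group, and climb back along the path of $\pi_0$ until we reach $K_m$. No step of this computation involves $F$.

\subsection{The case of positive level}

Let $0<\rho<\rho_i$. For $X\in\g_{x,-\rho}$, let $\mu_{x,\rho}(X)$ be $\vol(H_x^{\rho+})$ times the total multiplicity in $\pi$ of the extensions of $\theta_{x,\rho}$ with derivative $X$. This function is non-negative and $L_x$-invariant.

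\begin{lemma}\label{local}
Let $(x_1,s)$ be close to $(x,\rho)$, and let $\uu$ be the image of $\fa_{x_1,s+}\cap B$ in $\g_{x,\rho}$. Then
\begin{equation}\label{near}
d_\bp(x_1,s)=|\uu|\sum_{X\in\uu^\perp}\mu_{x,\rho}(X).
\end{equation}
Given $\varphi$, let $\bp^*$ be $\bp$ followed by $(\rho,\varphi)$ if $\varphi\ne T$, and let $\bp^*=\bp$ if $\varphi=T$. If $x=y*w$, then for every integer vector $\lambda$ and all small $\varepsilon>0$,
\begin{equation}\label{below}
d_{\bp^*}(y+\varepsilon\lambda,\rho-\varepsilon/2)=\frac{|\g_{x,\rho}|}{|S_\lambda|}\sum_{X\in S_\lambda}\mu_{x,\rho}(X).
\end{equation}
\end{lemma}
\begin{proof}
Put $H=H_x^{\rho+}$. The group $J_x^\rho$ acts on $\pi^{\theta_{x,\rho}}$; let $t$ be its character. We claim that $t$ vanishes outside $(U_x^\rho\cap B)H$.

If $h\in J_x^\rho\setminus H_x^\rho$, Theorem \ref{facts}(2) gives $g\in J_x^\rho$ with $\theta_x([g,h])\ne1$. As $[g,h]\in H$, we have $t(h)=t(ghg^{-1})=\theta_x([g,h])t(h)$, so $t(h)=0$. On $H_x^\rho$, the character $t$ is a sum of extensions of $\theta_{x,\rho}$. By Theorem \ref{facts}(3), their multiplicities depend only on their derivatives. So $t|_{H_x^\rho}$ is unchanged when multiplied by a character of $H_x^\rho/(U_x^\rho\cap B)H$. This proves the claim.

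Put $H_1=H_{x_1}^{s+}$, so that $H\subseteq H_1\subseteq J_x^\rho$. For any character $\chi$ of $H_1$ extending $\theta_{x,\rho}$,
\[\vol(H_1)\dim\pi^\chi=\vol(H)\sum_{h\in H_1/H}\chi(h)^{-1}t(h).\]
Since $H_1\cap B=U_{x_1}^{s+}\cap B$, only the cosets of the elements $1+Y$, $Y\in\uu$, contribute. For these,
\[\vol(H)\,t(1+Y)=\theta_x(1+Y)\sum_X\mu_{x,\rho}(X)\langle X,Y\rangle.\]
Taking $\chi=\theta_{x_1,s}$, which agrees with $\theta_x$ on these elements, gives \eqref{near}.

For \eqref{below}, take $x_1=(y+\varepsilon\lambda)*w$ and $s=\rho-\varepsilon/2$, and let $\chi$ be the character attached to $\bp^*$ at this point. By \eqref{groups} and \eqref{chars}, it is defined on $H_1$, it extends $\theta_{x,\rho}$, and $\chi(1+Y)=\theta_x(1+Y)\langle C,Y\rangle$. The space $\uu$ consists of the blocks with $\lambda_a\ge\lambda_b$. Hence $C+\uu^\perp=S_\lambda$, and \eqref{below} follows.
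\end{proof}

\begin{cor}\label{constant}
The function $d_\bp$ is constant on any segment in the region $0<\rho<\rho_i$ along which $U_x^{\rho+}\cap B$ is constant. The function $d_\bp(x,0)$ is constant on any segment along which $\fa_{x,0}$ is constant. The second assertion also holds if $\pi$ is only a finite-dimensional representation of $U_x^{0+}$.
\end{cor}
\begin{proof}
A segment meets finitely many cells, and at each of its points we apply \eqref{near} with $\uu=0$. For the second assertion, $H_x=H_x^{\rho+}$ along the whole segment if $\rho>0$ is small. The proof of \eqref{near} used only the action of $U_x^{0+}$.
\end{proof}

\subsection{The case of level zero}

\begin{lemma}\label{zero}
Suppose that $\pi^{\theta_0}\cong\kappa\otimes\tau$, where $\tau$ is a representation of $\GL_k(\F_{q^{f_i}})$. Let $0\le\rho<\rho_i$ and $\rho+\max_{a,b}(z_a-z_b)<1/e$. Let $N_\rho\subseteq\GL_k(\F_{q^{f_i}})$ be the unipotent group of matrices $g$ with $(g-1)_{ab}=0$ unless $z_a-z_b>\rho$. Then
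\[d_\bp(z,\rho)=\vol(H_0)\dim\eta_0\sum_{g\in N_\rho}\tr\tau(g).\]
\end{lemma}
\begin{proof}
By Corollary \ref{constant} we may replace $(z,\rho)$ by $(\varepsilon z,\varepsilon\rho)$ with $\varepsilon>0$ small. Then $H_0\subseteq H_z^{\rho+}\subseteq H_z\subseteq J_0$. The groups $H_z^{\rho+}$ and $H_z$ have the same intersection $H_\flat$ with $J_0^{0+}$, and their images in $J_0/J_0^{0+}$ are $N_\rho$ and $N_0$. Let $\kappa_\flat$ be the subspace of $\kappa$ on which $H_\flat$ acts by $\theta_z$. Its dimension is $\dim\eta_0/[H_\flat:H_0]$.

We claim that all of $H_z$ acts on $\kappa_\flat$ by $\theta_z$. Given this, $\pi^{\theta_{z,\rho}}=\kappa_\flat\otimes\tau^{N_\rho}$, and the formula follows.

Let $\xi$ be the representation of $U_z^{0+}$ induced from the restriction of $\kappa$ to $S=(U_z^{0+}\cap B)J_0^{0+}$. The elements of $U_z^{0+}$ that intertwine $\theta_0$ lie in $S$, by Theorem \ref{facts}(3). So Mackey's formula gives $\xi^{\theta_0}=\kappa$, and therefore $\xi^{\theta_z}\subseteq\kappa_\flat$.

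Let $z_1$ define a lattice chain with $\fa_{z_1,0}=\fa_{z,0}$. By Theorem \ref{types}(1), $\xi$ is irreducible and induced from $\eta_{z_1}$. By Corollary \ref{constant},
\begin{align*}
\vol(H_z)\dim\xi^{\theta_z}&=\vol(H_{z_1})\dim\eta_{z_1}=\frac{\vol(J_{z_1}^{0+})}{\dim\eta_{z_1}}=\frac{\vol(U_z^{0+})}{\dim\xi}\\
&=\frac{\vol(S)}{\dim\eta_0}=|N_0|\vol(H_0)\dim\eta_0=\vol(H_z)\dim\kappa_\flat.
\end{align*}
So $\xi^{\theta_z}=\kappa_\flat$, as claimed.
\end{proof}

\subsection{Proof of Theorem \ref{second}}

The following is the classification of \cite{BK}, with its choices organized by paths.

\begin{prop}\label{param}
Every cuspidal representation $\pi_0$ of $\GL_n(F)$ contains a character $\theta_x$ for exactly one path. Hence these representations, up to unramified twist, are parametrized by the pairs $(\bp,\sigma)$, where $n=e_if_ik$ and $\sigma$ is a cuspidal representation of $\GL_k(\F_{q^{f_i}})$.
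\end{prop}
\begin{proof}
Say that $\pi_0$ reaches $\bp$ if $e_if_i$ divides $n$ and $d_\bp$ is not identically zero. It reaches the empty path. If it reaches $\bp$, Lemma \ref{cells}(2),(3) show that there is a point with $d_\bp(x,\rho)\ne0$ and $\rho$ minimal.

Suppose that $\rho>0$, and choose $X$ with $\mu_{x,\rho}(X)>0$. It has some type $\varphi$, by Theorem \ref{facts}(4). By Lemma \ref{linear}(1) and \eqref{below}, $d_{\bp^*}$ is non-zero at some level below $\rho$. Minimality gives $\varphi\ne T$, so $\pi_0$ reaches a longer path. The levels in these paths decrease and lie in $\frac1n\Z$. So after finitely many steps we get $\rho=0$, and $\pi_0$ contains some $\theta_x$. By Corollary \ref{constant}, we may take $x$ to be a lattice chain.

Now take two distinct paths, and let $\delta$ be the largest level at which they differ. By \eqref{chars}, their characters restrict at level $\delta$ to extensions of characters $\theta_{x,\delta}$ of the common initial part. The derivatives have different types, where a path with no term at level $\delta$ gives type $T$. By Lemma \ref{sametype}, these restrictions do not intertwine. This proves uniqueness. The last assertion is Theorem \ref{types}(2).
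\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Let $\pi_0,\pi_0'$ be cuspidal representations over $F,F'$ with the same parameter. Put $\pi=\St_r(\pi_0)$ and $\pi'=\St_r(\pi_0')$. Let the path have length $N$, and put $\rho_{N+1}=0$. Let $d_i,d_i'$ be the functions attached to $\pi,\pi'$ and to the first $i$ terms of the path. We prove by descending induction on $i$ that
\begin{equation}\label{claim}
d_i(x,\rho)=d_i'(x,\rho)\qquad\text{for all $x$ and all }\rho_{i+1}\le\rho<\rho_i.
\end{equation}

First we find the support of the functions $\mu_{x,\rho}$ of stage $i$. The representation $\pi$ contains the character $\theta_0$ of the whole path. By \eqref{chars}, its restriction to level $\rho$ is an extension of a character of stage $i$. The derivative is $0$ if $\rho>\rho_{i+1}$, and has type $\varphi_{i+1}$ if $\rho=\rho_{i+1}>0$. Since $\pi$ is irreducible, Lemma \ref{sametype} shows that every $\mu_{x,\rho}$ is supported on type $T$ in the first case, and on type $\varphi_{i+1}$ in the second. The same holds for $\pi'$.

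Suppose that \eqref{claim} fails. The set where it fails is periodic and is a union of cells, intersected with the given range of levels. So its closure contains a rational point $(x,\rho)$ with $\rho$ minimal. We get a contradiction by showing that $d_i=d_i'$ near this point.

If $\rho>\rho_{i+1}$, then $d_i=d_i'$ at all levels slightly below $\rho$. By \eqref{below} with $\varphi=T$ and Lemma \ref{linear}, we get $\mu_{x,\rho}=\mu'_{x,\rho}$. Now apply \eqref{near}.

If $\rho=\rho_{i+1}>0$, then either $\g_{x,-\rho}$ has no element of type $\varphi_{i+1}$, and $\mu_{x,\rho}=\mu'_{x,\rho}=0$, or we may assume that $x=y*w$. In the latter case, $d_{i+1}=d'_{i+1}$ slightly below $\rho$ by induction. By \eqref{below} with $\varphi=\varphi_{i+1}$ and Lemma \ref{linear}, again $\mu_{x,\rho}=\mu'_{x,\rho}$. Now apply \eqref{near}.

If $\rho=0$, then $i=N$. By periodicity we may assume that $x\in[0,1/e)^{kr}$. Lemma \ref{zero} then applies to all nearby points. Its right hand side is the same for both fields, by Lemma \ref{cells}(1), Theorem \ref{types}(3) and Green's formula. This proves \eqref{claim}.

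If $m-1\ge\rho_1$, the case $i=0$ of \eqref{claim} gives $\dim\pi^{K_m}=\dim(\pi')^{K_m'}$. If $m-1<\rho_1$, both spaces are zero. Indeed, a fixed vector would give $\mu_{0,\rho_1}(0)>0$ at stage $0$, and $0$ does not have type $\varphi_1$.
\end{proof}

\section{Main theorem}\label{sec:main}

A Bernstein block $\fs$ of $G$ is given by unitary cuspidal representations $\pi_a$ of groups $\GL_{n_a}(F)$, distinct up to unramified twist, and by multiplicities $r_a$ with $\sum n_ar_a=n$. Proposition \ref{param} therefore gives a bijection $\fs\mapsto\fs'$ between the blocks of $G$ and of $G'$.

We recall the structure of a block \cite[\S\S5.6, 7.5--7.7]{BK}, \cite{BK2}. Parabolic induction from $\prod\GL_{n_ar_a}(F)$ is an equivalence from the product of the blocks $[\pi_a^{r_a}]$ onto $\fs$. Through simple types, this gives an equivalence $M$ from $\fs$ to the category of modules over
\[R=\bigotimes_a\cH(r_a,q^{n_a/e(\pi_a)}),\]
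where $e(\pi_a)$ is the ramification index of the path of $\pi_a$. We choose the isomorphisms of the Hecke algebras of the types with the factors of $R$ to preserve supports and involutions. The equivalence $M$ is compatible with parabolic induction. It sends products of the representations $\St_j(\pi_a)$ to a test family. For irreducible $\pi$, the dimension of $M(\pi)$ is at most the length of the Jacquet module of $\pi$ for the Levi subgroup $\prod\GL_{n_a}(F)^{r_a}$.

The block $\fs'$ has the same algebra $R$. We define $\pi\mapsto\pi'$ by $M(\pi)\cong M'(\pi')$.

Let $P_m$ be the image under $M$ of the $\fs$-component of $\cH(G)e_m$. It is finitely generated and projective, and $\Hom_R(P_m,M(\pi))=\pi^{K_m}$.

\begin{prop}\label{proj}
$P_m\cong P_m'$ for every block and every $m\ge1$.
\end{prop}
\begin{proof}
The dimension of the $K_m$-fixed vectors in a parabolically induced representation is the product of the corresponding dimensions for the factors, times the number of flags of the given shape over $\cO/\fp^m$. This number depends on $F$ only through $q$. So Theorem \ref{second} and Lemma \ref{stable} give $P_m\oplus R^j\cong P_m'\oplus R^j$. This is enough if $P_m=0$, or if $r=\sum r_a=1$, when $R=\C[X^{\pm1}]$. Assume that neither holds. Then every $\pi_a$ has non-zero fixed vectors at level $m$.

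We check the hypotheses of Lemma \ref{cancel}. If $\fs$ contains no character of $G$, put $I=R$. Otherwise $\fs$ is a twist of the Iwahori block, and its characters are the simple modules of a quotient $R/I\cong\C[z^{\pm1}]$. They are trivial on $K_m$, so $IP_m\ne P_m$.

Let $\pi\in\fs$ be irreducible and not a character. By Jacquet's lemma, $\pi^{K_m}$ maps onto the level $m$ fixed vectors of the Jacquet module mentioned above. The image has dimension at least $\dim M(\pi)$. We bound the kernel from below.

Let $N\cong M_{n_1\times(n-n_1)}(\cO)$ be the intersection of $K_0$ with the unipotent radical of the standard parabolic of shape $(n_1,n-n_1)$. Suppose that $N$ acts trivially on $\pi^{K_m}$. Then so does its normal closure $\SL_n(\cO)$ in $K_0$. For $g=\mathrm{diag}(\varpi,1,\dots,1)$ we have $g^{-1}K_mg\subseteq\SL_n(\cO)K_m$. So $\pi^{K_m}$ is stable under $g$ and $K_0$, hence under $G$. This makes $\pi$ a character, which we excluded.

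Thus a non-trivial character of $N$ occurs in $\pi^{K_m}$. Its orbit under $\GL_{n_1}(\cO)\times\GL_{n-n_1}(\cO)$ has at least $q^{\max(n_1,n-n_1)}-1$ elements, and all their eigenspaces lie in the kernel. Since $n-n_1\ge r-1$, this number is at least $r$ unless $n=q=2$. If $n=q=2$ and $m\ge2$, then $\pi$ is a principal series or a twist of the Steinberg representation, and $\dim\pi^{K_m}\ge3\cdot2^{m-1}-1\ge\dim M(\pi)+2$. In all these cases Lemma \ref{cancel} applies.

If $n=q=2$ and $m=1$, then $\fs$ is the Iwahori block. Decomposing $\C[\GL_2(\F_2)]$ gives $P_1=R\otimes_{R_0}(1\oplus\mathrm{sgn}\oplus\mathrm{sgn})$ for both fields.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) follows from Proposition \ref{proj}.

\emph{Part (2).} Suppose first that $\fs=[\pi_1^{r}]$, with simple type $(J,\lambda)$. By \cite{BHK2}, $M$ carries the Plancherel measure on $\fs$ to $\dim\lambda/\vol(J)$ times the Plancherel measure of $R$. Let $(\bp,\sigma)$ be the parameter of $\pi_1$, and let $z$ be the lattice chain with $r$ equal steps in $E^{kr}$. The constant is
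\[\frac{\dim\eta_z\,(\dim\sigma)^r}{\vol(J_z^{0+})\,|\GL_k(\F_{q^{f_i}})|^r}.\]
By Lemma \ref{cells}(1), it is the same for both fields.

For a general block we use the Plancherel formula \cite{WalP} and Shahidi's formula for the $\mu$-function (see \cite[\S6]{BHK1}). They show that the measure on $\fs$ is the product of the measures on the blocks $[\pi_a^{r_a}]$, multiplied by
\[\gamma\prod_{a<b}q^{r_ar_b\,(n_an_b+\mathrm{sw}(\pi_a\times\pi_b^\vee))}.\]
Here $\gamma$ depends only on $q$ and the numbers $n_a,r_a$, and $\mathrm{sw}$ is the Swan conductor of the pair.

The conductor formula of \cite{BHK1}, in the form given in \cite[\S\S4--5]{BH}, states that $\mathrm{sw}(\pi_a\times\pi_b^\vee)=n_an_b\,\phi(\delta)$. The number $\delta$ is the infimum of the levels at which the truncated endo-classes of $\pi_a$ and $\pi_b$ agree. In terms of the path of $\pi_a$, the continuous function $\phi$ satisfies $\phi(s)=s$ for $s\ge\rho_1$ and has slope $1/(e_jf_j)$ on $(\rho_{j+1},\rho_j)$. By the proof of Proposition \ref{param}, $\delta$ is the largest level at which the two paths differ, or $0$ if they coincide. So the conductors are the same for both fields, which proves (2).

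\emph{Part (3).} The algebra $\cH(G)$ is the direct sum of its blocks $\cH_\fs$. Fix $\fs$, and let $m_0\ge m$ be minimal with $P_{m_0}\ne0$. Then every irreducible representation in $\fs$ has non-zero $K_{m_0}$-fixed vectors. For $j>m_0$, let $Q_j$ be the projective $R$-module attached to the idempotent $e_j-e_{j-1}$, and put $Q=\bigoplus_jQ_j$. The algebra $\cH_\fs$ is opposite to the algebra of endomorphisms of $P_{m_0}\oplus\bigoplus_jQ_j$ with finitely many non-zero matrix entries.

Call an isomorphism between direct sums \emph{finitary} if it and its inverse have finitely many non-zero entries in each row and column. We construct a finitary isomorphism $Q\cong Q'$.

Fix $j$. A simple quotient $M'(\pi')$ of $Q_j'$ has $\dim(\pi')^{K'_j}\ge2$, so $\pi'$ is infinite-dimensional. By (1), so is $\pi$. Hence $M(\pi)$ is a quotient of $Q_h$ for infinitely many $h$. Given a proper submodule of $Q_j'$, we can therefore enlarge it by the image of a map from some $Q_h$, with $h$ as large as we wish. As $Q_j'$ is noetherian and projective, it is a direct summand of a finite sum of distinct modules $Q_h$ with arbitrarily large indices.

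Using disjoint finite sets of indices, we split off from $Q$ infinitely many copies of every $Q_j'$. Reindexing these copies gives a finitary isomorphism $Q\cong Q\oplus Q'$. By symmetry, there is also a finitary isomorphism $Q'\cong Q\oplus Q'$.

Together with Proposition \ref{proj}, this gives an isomorphism $\cH_\fs\cong\cH_{\fs'}$ that induces $\pi\mapsto\pi'$. It matches the components of $e_m$ and $e_m'$, which are the projections onto $P_{m_0}$ and $P'_{m_0}$ if $m_0=m$, and are zero otherwise. Let $\Phi$ be the sum of these isomorphisms over all blocks. Then $\tr\pi(f)=\tr\pi'(\Phi(f))$ for all $\pi$. By (2) and the Plancherel formula, $\Phi(f)(1)=f(1)$.
\end{proof}

\end{document}
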